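\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\title{The ergodic actions of the unitary group of a factor and of the automorphism group of the AFD ${\rm II}_1$-factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
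The ergodic nonsingular actions are classified for the unitary group of any factor of type II or III with separable predual, and for the automorphism group of the approximately finite dimensional (AFD) ${\rm II}_1$-factor. They are exactly the quotients of ergodic Gaussian actions by compact groups.
\end{abstract}

\section{Introduction}

Let $M$ be a factor of type II or III whose predual is separable, and let $U(M)$ be its unitary group with the strong operator topology. We reserve the letter $R$ for the AFD ${\rm II}_1$-factor. Write $L_0$ for the space of trace zero vectors in $L^2(R,{\rm tr})$ and $H$ for the real Hilbert space of self-adjoint vectors in $L_0$. Then $\Aut R$ is a closed subgroup of the orthogonal group $O(H)$, and the group $\Inn R=\Ad U(R)$ is dense in $\Aut R$. All Hilbert spaces below are separable, and all group representations are strongly continuous.

Nessonov and Sinel'shchikov \cite[Theorem 2]{NS} proved that the commutant of $\Aut R$ in $L_0^{\otimes k}$ is spanned by the permutations of the tensor factors. Thus the Schur functors $S_\lambda(L_0)\subset L_0^{\otimes k}$, indexed by the Young diagrams with $k$ boxes, are irreducible and pairwise inequivalent. In other words, the tensor representations do not distinguish $\Aut R$ from $O(H)$. Here we solve the corresponding nonlinear problem: we find all ergodic actions on measure spaces, both for $\Aut R$ and for $U(M)$ with arbitrary $M$.

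An {\it action} of a Polish group $G$ on a standard probability space $(\Omega,\mu)$ is a homomorphism $\alpha:G\to\Aut L^\infty(\Omega,\mu)$ whose Koopman representation in $L^2(\Omega,\mu)$ is continuous. The measure need only be quasi-invariant, and no point realization is required. The action is {\it ergodic} if only the constants are fixed.

\begin{Th}\label{invariant}
Every action of $U(M)$ or of $\Aut R$ preserves a probability measure equivalent to $\mu$.
\end{Th}

For the full symmetric group, Nessonov \cite{N1} obtained such a statement with a $\sigma$-finite invariant measure. Tsankov \cite{Ts} extended it to the non-archimedean Roelcke precompact groups.

For a real Hilbert space $V$, let $\Omega_V$ be the probability space generated by centered Gaussian variables $v\in V$ with covariance $\langle v,v'\rangle$. One has the Wiener chaos decomposition $L^2(\Omega_V)=\bigoplus_{k\ge0}\Sym^kV_\C$, and a contraction $A:V\to V'$ induces the Markov operator $\Gamma(A)=\bigoplus_k A^{\otimes k}$; see \cite{Ja}. An orthogonal representation of $G$ in $V$ therefore gives an action on $\Omega_V$, called {\it Gaussian}. If a compact subgroup $K\subset O(V)$ commutes with $G$, we write $\Omega_V/K$ for the action of $G$ on the fixed point algebra $L^\infty(\Omega_V)^K$. Call such a pair $(V,K)$ {\it admissible} if $V$ has no nonzero $G$-fixed vectors. The main result is the following.

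\begin{Th}\label{main}
Let $G=U(M)$. The action $\Omega_V/K$ is ergodic for every admissible pair $(V,K)$, and every ergodic action of $G$ is isomorphic to one of these. Every isomorphism from $\Omega_V/K$ to $\Omega_{V'}/K'$ is induced by an orthogonal intertwiner $A:V\to V'$ with $AKA^{-1}=K'$.
\end{Th}

\begin{Co}\label{countable}
Let $\Lambda$ be a countable dense subgroup of $U(M)$. If the Koopman representation of an ergodic measure preserving action of $\Lambda$ extends continuously to $U(M)$, then the action is isomorphic to some $\Omega_V/K$.
\end{Co}

The closest earlier results concern algebras of type I. Kallenberg \cite{Ka} represented the rotation invariant random multilinear functionals on a Hilbert space by Wiener--It\^o integrals; for matrices see Aldous \cite{Al} and Olshanski and Vershik \cite{OV}. A commutative prototype of Corollary \ref{countable} is the theorem of Foia\c s and Str\u atil\u a \cite{FS}, together with the description of the factors of Gaussian--Kronecker systems in \cite{LPT}. The non-free actions of ergodic full groups were classified in \cite{CGL}. A general factor has no dense increasing union of compact unitary subgroups, and even for $U(R)$ the ergodic decomposition is not available (Remark \ref{nodecomposition}). So a different method is needed here.

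For $\Aut R$ the duality of \cite{NS} makes the parameters explicit.

\begin{Th}\label{autR}
The ergodic actions of $\Aut R$ are exactly the actions $\Omega_V/K$ with
$$
V=\bigoplus_{\lambda\ne\varnothing}S_\lambda(H)\otimes E_\lambda,\qquad K\subset\prod_{\lambda\ne\varnothing}O(E_\lambda),
$$
where the $E_\lambda$ are real Hilbert spaces and $K$ is a compact subgroup. The dimensions of the $E_\lambda$ and the conjugacy class of $K$ form a complete invariant. Every action of $\Aut R$, ergodic or not, is the restriction of an action of $O(H)$.
\end{Th}

Thus no action of $\Aut R$ on a commutative von Neumann algebra detects the multiplication of $R$.

We also determine the cocycles. Let $L$ be a Polish group and let $L^0(\Omega,L)$ be the group of measurable maps $\Omega\to L$, with convergence in measure. A {\it cocycle} is a continuous map $c:G\to L^0(\Omega,L)$ such that $c(gh)=c(g)\alpha_g(c(h))$.

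\begin{Th}\label{cocycles}
Let $G$ be $U(M)$ or $\Aut R$, let $V$ be an orthogonal representation of $G$ without nonzero fixed vectors, and let $L$ be any closed subgroup of the unitary group of a Hilbert space. Every cocycle $c:G\to L^0(\Omega_V,L)$ has the form $c(g)=w\rho(g)\alpha_g(w)^{-1}$, where $w\in L^0(\Omega_V,L)$ and $\rho:G\to L$ is a continuous homomorphism.
\end{Th}

In Popa's cocycle superrigidity theorem \cite{Po2} the target lies in the unitary group of a finite von Neumann algebra. No such restriction appears here.

The proof of Theorem \ref{main} goes as follows. The space $L^2(\Omega)$ carries a grading by degree, and the functions of bounded degree form an algebra. By averaging over some of the tensor indices, we show that a non-Gaussian part of a homogeneous function correlates, in an ergodic extension, with a product of functions of smaller degree. In an extension where all such correlations are exhausted, the functions that remain are jointly Gaussian and generate the $\sigma$-algebra.

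\section{Proof of Theorem \ref{invariant}}

\subsection{The degree of a vector}

Set $G=U(M)$. Given a unitary representation $\pi$ of $G$ and $x=x^*\in M$, define $d\pi(x)$ by $\pi(e^{itx})=e^{it\,d\pi(x)}$. If $\pi$ is norm continuous, $d\pi$ extends complex linearly to a $*$-homomorphism of Lie algebras.

A {\it multimodule} of type $(p,q)$ is a Hilbert space $\cK$ with $p$ normal unital $*$-representations $\ell_i$ and $q$ normal unital $*$-antirepresentations $r_j$ of $M$, any two of which commute. We call them the left and right {\it legs}. The group $G$ acts in $\cK$ by
$$
\pi(u)=\prod_i\ell_i(u)\prod_jr_j(u^*),\qquad d\pi(x)=\sum_i\ell_i(x)-\sum_jr_j(x).
$$
The conjugate space $\overline\cK$ is a multimodule of type $(q,p)$. A {\it link} is a pair $(i,j)$ of a left leg and a right leg. Let $C_{ij}$ be the projection onto the vectors that are {\it central} at this link, that is, satisfy $\ell_i(x)\xi=r_j(x)\xi$ for all $x\in M$. It commutes with $\pi(G)$. Put $\cK^0=\bigcap_{i,j}\ker C_{ij}$.

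The proof of the next auxiliary statement is postponed to Section \ref{tensor}.

\begin{Prop}\label{reps}
Every unitary representation of $U(M)$ is a direct sum of representations each of which is contained in $\cK^0$ for some multimodule $\cK$.
\end{Prop}

Let $F\subset M$ be a unital subfactor of type ${\rm I}_n$ (a {\it matrix subfactor}) with matrix units $e_{kl}$. The projection onto the $F$-central vectors is
\begin{equation}\label{CF}
C^F_{ij}=\int_{U(F)}\ell_i(u)r_j(u^*)\,du=\frac1n\sum_{k,l}\ell_i(e_{kl})r_j(e_{lk}).
\end{equation}

\begin{Lm}\label{adapted}
For any countable family of multimodules there is a strictly increasing sequence of matrix subfactors $F_m$ such that $C_{ij}^{F_m}\to C_{ij}$ strongly, for every link of every member of the family.
\end{Lm}

We call such a sequence {\it adapted}.

\begin{proof}
If $M$ is infinite, it contains a unital copy of $B(\ell^2)$, which is generated by an increasing sequence $F_m$. A vector $\xi$ central for all $F_m$ gives a normal trace $\langle\ell_i(\cdot)\xi,\xi\rangle$ on $B(\ell^2)$, so $\xi=0$. Hence $C_{ij}^{F_m}\to0=C_{ij}$.

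For finite $M$ we use Popa's incremental method \cite{Po1}. Suppose that $F$ is given, $C_{ij}\xi=0$, and $\eta=C^F_{ij}\xi\ne0$. Put $N=F'\cap M$. The vector of least norm in the closed convex hull of $\{\ell_i(u)r_j(u^*)\eta:u\in U(N)\}$ is central for $F$ and for $N$, and lies in $\ker C_{ij}$. It is therefore zero, and
$$
\operatorname{Re}\langle\ell_i(u)r_j(u^*)\eta,\eta\rangle<\tfrac12\|\eta\|^2
$$
for some $u\in U(N)$. After a small perturbation, $u$ has finite spectrum and spectral projections of rational trace. Then $F$ and $u$ lie in a matrix subfactor $\tilde F$, and
$$
\|C_{ij}^{\tilde F}\xi\|^2\le\tfrac14\|\eta+\ell_i(u)r_j(u^*)\eta\|^2\le\tfrac34\|C^F_{ij}\xi\|^2 .
$$
Repeat this step infinitely often for each link and each vector in a countable dense subset of $\ker C_{ij}$.
\end{proof}

Let $\pi$ be a unitary representation of $G$ in $\cH$. Collecting the summands of Proposition \ref{reps} by type, we obtain $\cH=\bigoplus\cH_{p,q}$ with $\cH_{p,q}\subset\cK_{p,q}^0$. The vectors of $\cH_d=\bigoplus_{p+q=d}\cH_{p,q}$ are said to have {\it degree} $d$. The representation is norm continuous on $\cH_d$. Consider there the Casimir operator
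$$
\Delta_F=\frac1n\sum_{k,l}d\pi(e_{kl})d\pi(e_{lk})=\sum_\nu d\pi(x_\nu)^2,
$$
where $\{x_\nu\}$ is a self-adjoint basis of $F$, orthonormal for $n\operatorname{Tr}(xy)$. Expanding in the legs gives $\Delta_F=d-2\sum_{i,j}C^F_{ij}+n^{-1}\Sigma$. Here $\Sigma$ is a sum of at most $d(d-1)$ self-adjoint unitaries, namely the flips $\sum_{k,l}\ell_i(e_{kl})\ell_{i'}(e_{lk})$, $i\ne i'$, and their analogues for right legs. Hence, for an adapted sequence,
\begin{equation}\label{casimir}
0\le\Delta_{F_m}\le d^2\quad\text{and}\quad\Delta_{F_m}\to d\ \text{ strongly on }\cH_d.
\end{equation}

\begin{Lm}\label{degree}
\begin{description}
\item[a)] Bounded linear and antilinear intertwiners preserve the degree. In particular, $\cH_d$ does not depend on the choices made.
\item[b)] In a tensor product of representations, $\cH_d\otimes\cH'_{d'}$ has degree $d+d'$.
\item[c)] For an adapted sequence, $\cH_0$ is the space of vectors fixed by $\bigcup_mSU(F_m)$. It is also the space of $G$-fixed vectors.
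\end{description}
\end{Lm}

\begin{proof}
For a), apply (\ref{casimir}) with a sequence adapted to both representations. For b), consider a vector of $\cK\otimes\cK'$ that is central at a link joining $\cK$ to $\cK'$. It is a Hilbert--Schmidt intertwiner between normal representations of $M$, and it vanishes because $M$ has no nonzero finite dimensional normal representations. So $\cK^0\otimes\cK'^0\subset(\cK\otimes\cK')^0$. For c), if $\xi\in\cH_d$ is fixed by $SU(F)$, then $\|\Delta_F\xi\|=n^{-2}\|d\pi(1)^2\xi\|\le d^2n^{-2}\|\xi\|$. Now use (\ref{casimir}).
\end{proof}

\subsection{The invariant measure}

Let $\pi$ be the Koopman representation of an action of $G$, and let $d$ be the least degree that occurs in it. The space $\cH_d$ is stable under complex conjugation. Take a real $f\in\cH_d$ and write $|f|=\sum_{k\ge d}f_k$ with $f_k\in\cH_k$. The inequality $\|\pi(u)|f|-|f|\|\le\|\pi(u)f-f\|$ gives
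$$
\sum_k\|d\pi(x)f_k\|^2\le\|d\pi(x)f\|^2\qquad(x=x^*).
$$
Sum over the basis $\{x_\nu\}$ of $F_m$ and apply (\ref{casimir}). We get $\sum_kk\|f_k\|^2\le d\|f\|^2$, so $|f|\in\cH_d$.

Thus the real part of $\cH_d$ is a closed sublattice of $L^2(\Omega;\mathbb R)$. It is therefore of the form $L^2(Y;\mathbb R)$, and each $\pi(u)$ acts on it as the Koopman operator of a nonsingular transformation of $Y$. A nontrivial transformation moves some set of positive measure off itself, so its Koopman operator is at distance at least $\sqrt2$ from $1$. But $\pi$ is norm continuous on $\cH_d$, and $G$ is connected in norm. Hence $G$ acts trivially on $\cH_d$.

For $0\ne f\in\cH_d$ the finite measure $|f|^2\mu$ is invariant. Its support is invariant as well, and exhaustion gives an invariant probability measure equivalent to $\mu$. Given an action of $\Aut R$, apply this to $U(R)$, acting through $\Ad$, and use the density of $\Inn R$. \qed

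\section{Proof of Theorem \ref{main}}\label{proofmain}

From now on all actions preserve a probability measure. For an ergodic action this measure is unique in its class, so isomorphisms preserve it. An {\it extension} $\Omega'$ of $\Omega$ is an equivariant measure preserving inclusion $L^\infty(\Omega)\subset L^\infty(\Omega')$. In this section $G=U(M)$.

\subsection{The invariant trilinear forms}

Let $\cK_1,\cK_2,\cK_3$ be multimodules and let $T$ be a bounded $G$-invariant trilinear form on them. We regard $T$ as a functional on the algebraic tensor product, where the legs of all three multimodules act. A {\it matching} is a partition of all these legs into links. A form $T'$ is {\it balanced} at $(i,j)$ if $T'\ell_i(x)=T'r_j(x)$ for all $x\in M$.

\begin{Lm}\label{matchings}
One has $T=\sum_\sigma T_\sigma$, where $\sigma$ runs over the matchings and $T_\sigma$ is a bounded trilinear form balanced at every link of $\sigma$.
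\end{Lm}

\begin{proof}
Write $M=M_n(\C)\otimes N$, with $n$ greater than the total number of legs. Then $\cK_t$ is the tensor product of a column space $\C^n$ for each left leg, a row space $\C^n$ for each right leg, and an $N$-multimodule $\cE_t$. By the first fundamental theorem of invariant theory for $U(n)$, we have $T=\sum_\sigma{\rm contr}_\sigma\otimes t_\sigma$. Here ${\rm contr}_\sigma$ contracts the columns with the rows along $\sigma$, and $t_\sigma$ is a trilinear form on $\cE_1\times\cE_2\times\cE_3$. If a basis tensor $\beta$ has equal indices on linked legs and different indices on different links of $\sigma$, then $t_\sigma=T(\beta\otimes\cdot)$. In particular, $t_\sigma$ is bounded.

Fix $(i,j)\in\sigma$. Choose such a $\beta$ with index $1$ on this link and with the index $n$ unused. Let $\beta'$ be obtained by changing the index on $i$ to $n$, and $\beta''$ by changing both indices on the link to $n$. For $y\in N$, invariance gives
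$$
0=T\big(d\pi(e_{1n}\otimes y)(\beta'\otimes\epsilon)\big)=T(\beta\otimes\ell_i(y)\epsilon)-T(\beta''\otimes r_j(y)\epsilon).
$$
So $t_\sigma$ is balanced over $N$, and $T_\sigma={\rm contr}_\sigma\otimes t_\sigma$ is balanced over $M$.
\end{proof}

If $\sigma$ has a link $(i,j)$ inside one $\cK_t$, then $T_\sigma=T_\sigma C_{ij}$. Consequently, if $\cK_t$ has $d_t$ legs, then
\begin{equation}\label{count}
\parbox{0.82\textwidth}{\it on $\cK_1^0\times\cK_2^0\times\cK_3^0$ only matchings without such internal links contribute, and each of them has exactly $(d_1+d_2-d_3)/2$ links between $\cK_1$ and $\cK_2$.}
\end{equation}

Now fix a set $S$ of disjoint links, each joining a leg of $\cK_1$ and a leg of $\cK_2$. Let $\cK_{t,S}$ be the multimodule obtained from $\cK_t$ by ignoring the legs that occur in $S$. Take $u=(u_s)\in U(F)^S$ and $\xi\in\cK_t$, $t=1,2$. Define $\xi^u$ by applying to $\xi$, for every $s=(i,j)\in S$, that one of the operators $\ell_i(u_s)$, $r_j(u_s^*)$ which acts in $\cK_t$.

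\begin{Lm}\label{averaging}
Let $(F_m)$ be adapted to $\cK_1,\cK_2,\cK_3$. If $\xi_1\in\cK_{1,S}^0$, $\xi_2\in\cK_{2,S}^0$ and $\xi_3\in\cK_3^0$, then
$$
\lim_{m\to\infty}\int_{U(F_m)^S}T(\xi_1^u,\xi_2^u,\xi_3)\,du=\sum_{\sigma\supset S}T_\sigma(\xi_1,\xi_2,\xi_3).
$$
The right hand side is a $G$-invariant form on $\cK_{1,S}\times\cK_{2,S}\times\cK_3$.
\end{Lm}

\begin{proof}
If $\sigma\supset S$, then $T_\sigma(\xi_1^u,\xi_2^u,\xi_3)$ does not depend on $u$. The last assertion holds because $T_\sigma$ is also balanced at the links of $\sigma\setminus S$.

Suppose that $s=(i,j)\in S\setminus\sigma$. We must show that the integral of $T_\sigma$ tends to zero. The matching $\sigma$ contains links $(i,j')$ and $(i',j)$ with $i'\ne i$ and $j'\ne j$. Write $F=F_m\cong M_n(\C)$. Fix all coordinates of $u$ except $u_s$, and let $\eta_t$ be the result of applying them to $\xi_t$. Integration over $u_s$ gives $T_\sigma C^F_{ij}(\eta_1\otimes\eta_2\otimes\eta_3)$. There are two cases.

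{\it The legs $i'$ and $j'$ belong to different multimodules.} Since $T_\sigma$ is balanced,
$$
T_\sigma\ell_i(e_{kl})r_j(e_{lk})=T_\sigma\ell_i(e_{kl})r_j(e_{lk})\cdot\ell_i(e_{ll})r_j(e_{ll})\,\ell_{i'}(e_{kk})r_{j'}(e_{kk}).
$$
Let $\eta_t^{kl}$ be $\eta_t$ multiplied by those of the last four projections which act in $\cK_t$. Each of the indices $k,l$ enters exactly two of the three vectors, and in each of them through an orthogonal resolution of the identity. The Cauchy--Schwarz inequality, first in $l$ and then in $k$, gives $\sum_{k,l}\prod_t\|\eta_t^{kl}\|\le\prod_t\|\xi_t\|$. By (\ref{CF}), the integral is at most $n^{-1}\|T_\sigma\|\prod_t\|\xi_t\|$ in absolute value.

{\it The legs $i'$ and $j'$ belong to the same $\cK_t$.} We have $T_\sigma\ell_i(v)r_j(v^*)=T_\sigma\ell_{i'}(v^*)r_{j'}(v)$, whence $T_\sigma C^F_{ij}=T_\sigma C^F_{i'j'}$. So it is enough to show that the mean of $\|C^F_{i'j'}\eta_t\|^2$ over the other coordinates of $u$ tends to zero. If neither $i'$ nor $j'$ occurs in $S$, this norm equals $\|C^F_{i'j'}\xi_t\|$, which tends to $\|C_{i'j'}\xi_t\|=0$. If one of them occurs, say $i'$, the mean equals $n^{-2}\|\xi_t\|^2$, because
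$\int_{U(F)}\ell_{i'}(v)^*C^F_{i'j'}\ell_{i'}(v)\,dv=n^{-2}$.
\end{proof}

\subsection{The algebra of functions of bounded degree}

Let $\Omega$ be ergodic, $\cH=L^2(\Omega)$, and let $\cP$ be the algebraic sum of the spaces $\cH_d$. Define $\cN$ on $\cP$ by $\cN|_{\cH_d}=d$.

\begin{Lm}\label{polynomials}
\begin{description}
\item[a)] $\|f\|_{2k}\le(2k-1)^{d^2}\|f\|_2$ for $f\in\cH_d$ and $k\ge1$.
\item[b)] $\cH_{d_1}\cH_{d_2}\subset\bigoplus_{d\le d_1+d_2}\cH_d$. In particular, $\cP$ is an algebra.
\item[c)] The map $\gamma(f,g)=\frac12\big(f\cN g+g\cN f-\cN(fg)\big)$ is a derivation of $\cP$ in each argument, and $\int\gamma(f,g)=\int g\,\cN f$.
\end{description}
\end{Lm}

\begin{proof}
a) With the metric $n\operatorname{Tr}(x^*y)$, the group $SU(n)$ has Ricci curvature $1/2$. By the Bakry--\'Emery theorem \cite{BE}, its heat semigroup at time $\log(2k-1)$ is a contraction from $L^2$ to $L^{2k}$. Put $B=(2k-1)^{d^2}$. Then $\|\phi\|_{2k}\le B\|\phi\|_2$ on the finite dimensional span of the Laplace eigenfunctions with eigenvalues at most $d^2$.

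The Casimir operator of $SU(F_m)$ on $\cH_d$ is at most $\Delta_{F_m}\le d^2$. So $u\mapsto\alpha_u(f)$ is a finite sum of such eigenfunctions with coefficients in $L^2(\Omega)$. If $\mathbb E_m$ is the conditional expectation onto the $SU(F_m)$-invariant functions, it follows that
$$
\mathbb E_m\min(|f|^{2k},N)\le B^{2k}\big(\mathbb E_m|f|^2\big)^k\quad\text{almost everywhere, for every }N.
$$
By Lemma \ref{degree}c) and the reverse martingale theorem, $\mathbb E_m\phi\to\int\phi$ almost everywhere for $\phi\in L^1$. Let $m\to\infty$ and then $N\to\infty$.

b) The orthogonal projection $\cK_{p,q}\to\cH_{p,q}$ is an intertwiner, and by a) it is bounded into every $L^{2k}(\Omega)$. For three such maps $X_t:\cK_t\to L^2(\Omega)$, the form
\begin{equation}\label{form}
T(\xi_1,\xi_2,\xi_3)=\int X_1\xi_1\cdot X_2\xi_2\cdot X_3\xi_3
\end{equation}
is bounded and invariant. By (\ref{count}) it vanishes on $\cK_1^0\times\cK_2^0\times\cK_3^0$ if $d_3>d_1+d_2$.

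c) By a), each $d\pi(x)$ is a derivation of $\cP$. If $\cN$ is replaced by $\Delta_{F_m}$, then $\gamma(f,g)$ becomes $-\sum_\nu d\pi(x_\nu)f\cdot d\pi(x_\nu)g$, which is a derivation in each argument. Pass to the limit using (\ref{casimir}), a) and b). The integral formula follows from the orthogonality of the $\cH_d$ and their stability under conjugation.
\end{proof}

\subsection{Equivariant bundles and ergodic extensions}

An {\it equivariant bundle} over $\Omega$ is a Hilbert space $\cT$ with a normal unital representation of $L^\infty(\Omega)$ and a unitary representation $\pi$ of $G$ such that $\pi(g)(\phi s)=\alpha_g(\phi)\pi(g)s$. The pointwise inner product $(s,t)\in L^1(\Omega)$ is defined by $\int\phi\,(s,t)=\langle\phi s,t\rangle$. If $\Omega$ is ergodic, the multiplicity function of $\cT$ is constant. Then $\cT=L^2(\Omega;E)$ and $\pi(g)s=c(g)\alpha_g(s)$ for a cocycle $c$ with values in $U(E)$.

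\begin{Lm}\label{bundles}
An equivariant bundle over an ergodic $\Omega$ is a direct sum of equivariant subbundles $\cT_\iota$, each of which is isomorphic to a subbundle of a finite multiple of $L^2(\Omega_\iota)$ for some ergodic extension $\Omega_\iota$ of $\Omega$.
\end{Lm}

\begin{proof}
Take a maximal orthogonal family of equivariant subbundles of finite rank. This reduces the proof to two cases.

Suppose that $\dim E<\infty$. Apply the Mackey--Zimmer reduction theorem \cite[Corollary 3.8]{Zi} to a countable dense subgroup of $G$. After a measurable change of frame, the restriction of $c$ to this subgroup takes values in a closed subgroup $L\subset U(E)$ for which the skew product on $\Omega\times L$ is ergodic. By continuity all $c(g)$ take values in $L$, so the skew product is an ergodic action of $G$. The required embedding sends $s$ to the $E$-valued function $(\omega,l)\mapsto l^{-1}s(\omega)$.

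Suppose that $\cT$ has no nonzero equivariant subbundle of finite rank. Regard $E$ as a real Hilbert space and form the skew product on $\Omega\times\Omega_E$ with the cocycle $\Gamma(c)$. Its $L^2$-space is
$$
\bigoplus_{k,l\ge0}L^2(\Omega;\Sym^kE\otimes\Sym^l\overline E),
$$
and it contains $\cT$. A nonzero invariant vector with $k+l>0$ is an equivariant field of Hilbert--Schmidt operators $A$ with values in $E$ or $\overline E$. A spectral projection of $AA^*$ would give a subbundle of finite rank. So the skew product is ergodic.
\end{proof}

\begin{Rem}\label{nodecomposition}
One cannot simply take an arbitrary extension and pass to an ergodic component. Write $R=L^\infty(X)\rtimes\mathbb Z$ and diagonalize the right action of $L^\infty(X)$, so that $L^2(R)=L^2(X;\ell^2(\mathbb Z))$. Left multiplication gives an action of $U(R)$ on $X\times\Omega_{\ell^2(\mathbb Z)}$ which is trivial on $X$. In the fibre over $x$, a unitary $u\in L^\infty(X)$ acts through its values on the orbit of $x$, and these do not depend continuously on $u$. So the fibres are not actions of $U(R)$. We do not classify the non-ergodic actions of $U(M)$.
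\end{Rem}

The next proposition is the main step.

\begin{Prop}\label{splitting}
Let $\Omega$ be ergodic and let $f_1,f_2,h\in L^2(\Omega)$ have degrees $d_1,d_2,d$. Suppose that $|d_1-d_2|<d$ and $\int f_1f_2h\ne0$. Then there are an ergodic extension $\Omega'$ and functions $f_1',f_2'\in L^2(\Omega')$ of degrees less than $d$ such that $\int f_1'f_2'h\ne0$.
\end{Prop}

\begin{proof}
We may assume that each of the three functions lies in a single $\cH_{p,q}$. Write $f_1=X_1\xi_1$, $f_2=X_2\xi_2$, $h=X_3\xi_3$ with $\xi_t\in\cK_t^0$, and let $T$ be the form (\ref{form}). Group the matchings in (\ref{count}) according to their links between $\cK_1$ and $\cK_2$. We find a set $S$ of $k=(d_1+d_2-d)/2$ such links with
\begin{equation}\label{nonzero}
\sum_{\sigma\supset S}T_\sigma(\xi_1,\xi_2,\xi_3)\ne0.
\end{equation}
The hypothesis gives $d_1-k<d$ and $d_2-k<d$.

Let $W=\cK_{1,S}^0\oplus\overline{\cK_{2,S}^0}$, with the representation $\rho$ of $G$ given by the legs outside $S$. Its two summands have degrees $d_1-k$ and $d_2-k$. Choose $(F_m)$ adapted to all the multimodules $\cK_{p,q}$ of $L^2(\Omega)$. For $w=\xi\oplus\overline\eta$ put
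$$
Y(w,u)=X_1\xi^u+\overline{X_2\eta^u},\qquad
\kappa_m(w,w')=\int_{U(F_m)^S}Y(w,u)\overline{Y(w',u)}\,du .
$$
By Lemma \ref{polynomials}a), $\|\kappa_m(w,w')\|_2\le B\|w\|\|w'\|$ with $B$ independent of $m$.

Let $h'\in\cH_{p,q}$. Each of the four terms of $\int\kappa_m(w,w')h'$ has the form treated in Lemma \ref{averaging}. For the two mixed terms the links are those of $S$ or their conjugates. For the other two terms, each leg occurring in $S$ is linked to its copy in the conjugate multimodule. Therefore $\kappa_m(w,w')$ converges weakly in $L^2(\Omega)$ to some $\kappa(w,w')$. The invariance statement of that lemma gives
\begin{equation}\label{covariance}
\kappa(\rho(g)w,\rho(g)w')=\alpha_g\big(\kappa(w,w')\big)\qquad\text{for all }g\in G.
\end{equation}

On the algebraic tensor product $L^\infty(\Omega)\otimes W$ consider the form
$$
\langle\phi\otimes w,\phi'\otimes w'\rangle=\int\phi\,\overline{\phi'}\,\kappa(w,w').
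$$
It is positive semidefinite, since this holds for each $\kappa_m$. Let $\cT$ be the associated Hilbert space. By (\ref{covariance}), the operators $\alpha_g\otimes\rho(g)$ are unitary on $\cT$. They depend continuously on $g$ because $\|\phi\otimes w\|^2\le B\|\phi\|_4^2\|w\|^2$. So $\cT$ is an equivariant bundle, and $w\mapsto1\otimes w$ is a bounded intertwiner.

The vectors $s=1\otimes\xi_1$ and $t=1\otimes\overline{\xi_2}$ thus have degrees $d_1-k$ and $d_2-k$. The functions $(s,s)$ and $(t,t)$ lie in $L^2(\Omega)$, and $\int(s,t)h$ is the sum (\ref{nonzero}). Decompose $\cT$ as in Lemma \ref{bundles}. Since $\sum_\iota|(s_\iota,t_\iota)|\le(s,s)^{1/2}(t,t)^{1/2}$, there is $\iota$ with $\int(s_\iota,t_\iota)h\ne0$. The embedding of $\cT_\iota$ turns $s_\iota$ and $t_\iota$ into finite tuples $(s^\nu)$ and $(t^\nu)$ of functions on $\Omega_\iota$, of the same degrees, and
$$
\sum_\nu\int s^\nu\,\overline{t^\nu}\,h=\int(s_\iota,t_\iota)h\ne0 .
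$$
One of the pairs $s^\nu,\overline{t^\nu}$ is as required.
\end{proof}

\subsection{The Gaussian extension}

\begin{Prop}\label{cover}
Every ergodic action of $G$ has an extension of the form $\Omega_V$, where $V$ has no nonzero fixed vectors.
\end{Prop}

The proof begins with Austin's construction of sated extensions \cite{Au}. The principle that a polynomial which does not correlate with products is Gaussian appears in the limit theory of Wiener chaos \cite{HMP}. For the role of a constant $\gamma(f,f)$ see \cite{Le}.

\begin{proof}
For an ergodic action $\Omega'$, let $\mathbb E_d^{\Omega'}$ be the conditional expectation onto the $\sigma$-algebra generated by the functions of degree less than $d$. For fixed $h$, the number $\|\mathbb E_d^{\Omega'}h\|$ is at most $\|h\|$ and does not decrease when $\Omega'$ is extended.

Construct ergodic actions $\Omega_1=\Omega,\Omega_2,\dots$, each extending the previous one. At step $m$ we treat one pair $(h,d)$ with $h\in L^2(\Omega_m)$. We choose $\Omega_{m+1}$ so that $\|\mathbb E_d^{\Omega_{m+1}}h\|$ is within $1/m$ of its supremum over all ergodic extensions of $\Omega_m$. Arrange that every $d$ is treated infinitely often with every $h$ from a countable dense subset of each $L^2(\Omega_m)$. The inverse limit $\hat\Omega$ is an ergodic action, and
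\begin{equation}\label{sated}
\|\mathbb E_d^{\Omega'}h\|=\|\mathbb E_d^{\hat\Omega}h\|
\end{equation}
for all $d$, all $h\in L^2(\hat\Omega)$ and all ergodic extensions $\Omega'$ of $\hat\Omega$.

We now work in $\cH=L^2(\hat\Omega)$. For $d\ge1$ let $V_d$ be the space of real $h\in\cH_d$ with $\mathbb E_d^{\hat\Omega}h=0$, and put $V=\bigoplus_{d\ge1}V_d$. The operator $\mathbb E_d^{\hat\Omega}$ is an intertwiner. Hence $V$ is invariant and $\cH_d=(V_d)_\C\oplus\mathbb E_d^{\hat\Omega}\cH_d$. By induction on $d$, the space $V$ generates the $\sigma$-algebra of $\hat\Omega$. It remains to prove that its elements are Gaussian.

Let $h\in V_d$, and let $f_1,f_2$ have degrees $d_1,d_2$. Then
$$
\int f_1f_2h=0\qquad\text{unless}\quad|d_1-d_2|=d .
$$
For $|d_1-d_2|>d$ this is Lemma \ref{polynomials}b). For $|d_1-d_2|<d$ it follows from Proposition \ref{splitting}, since $\mathbb E_d^{\Omega'}h=0$ in every ergodic extension by (\ref{sated}).

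Take $h'\in V_{d'}$ with $d'\le d$. The product $hh'$ can have a component of degree $k$ only if $|k-d'|=d$. So $hh'-\int hh'$ has degree $d+d'$, and
$$
\gamma(h,h')=d\int hh',
$$
which is zero when $d'\ne d$. For a finite sum $z=\sum_dz_d$ with $z_d\in V_d$, Lemma \ref{polynomials}c) now gives
$$
d\int z_dz^k=\int\gamma(z_d,z^k)=k\int z^{k-1}\gamma(z_d,z)=kd\,\|z_d\|^2\int z^{k-1}.
$$
Thus $\int z=0$ and $\int z^{k+1}=k\|z\|^2\int z^{k-1}$. These are the moments of a centered Gaussian law, and they determine it. So $V$ is a Gaussian space and $\hat\Omega\cong\Omega_V$.
\end{proof}

\subsection{The joinings of Gaussian actions}

\begin{Lm}\label{linear}
Let $V,V',W$ be orthogonal representations of $G$ without nonzero fixed vectors.
\begin{description}
\item[a)] $\Omega_V$ is ergodic.
\item[b)] If $\Omega_W$ is an extension of $\Omega_V$, the inclusion maps $V$ into $W$.
\item[c)] The Markov operator of an ergodic joining of $\Omega_V$ and $\Omega_{V'}$ is $\Gamma(A)$ for a contractive intertwiner $A:V\to V'$.
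\end{description}
\end{Lm}

\begin{proof}
By Lemma \ref{degree}b), only degrees at least $k$ occur in the $k$-th chaos. This proves a).

For b), let $z\in V$ be a unit vector of degree $d$. Its image in $L^2(\Omega_W)$ has mean zero and lies in the chaoses of order at most $d$. Let $z_k$ be its highest nonzero chaos component. Choose a unit vector $w\in W$ such that the coefficient $b$ of $z_k$ along the Wick power ${:}w^k{:}$ is nonzero. The highest component of $z^N$ is the $N$-th Wick power of $z_k$, and its coefficient along ${:}w^{kN}{:}$ is $b^N$. Hence
$$
b^{2N}(kN)!\le\int z^{2N}=(2N-1)!!\qquad\text{for all }N,
$$
which forces $k=1$.

For c), the joining is an ergodic action of $G$, so it has an extension $\Omega_W$ by Proposition \ref{cover}. By b), both $V$ and $V'$ lie in $W$. Take for $A$ the orthogonal projection onto $V'$, restricted to $V$.
\end{proof}

\subsection{End of the proof}

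The passage from joinings to invariant subalgebras follows the scheme of \cite{LPT}. By Proposition \ref{cover}, an ergodic action is given by an invariant von Neumann subalgebra $\cA\subset L^\infty(\Omega_V)$. A symmetric $k$-tensor lies in $\Sym^kW_\C$ exactly when all its contractions with $k-1$ vectors lie in $W_\C$. So there is a smallest closed subspace $W\subset V$ with $\cA\subset L^\infty(\Omega_W)$, and it is invariant. Replacing $V$ by $W$, we may assume that $W=V$. In this case we call $\cA$ {\it full}.

If $\cA$ is full and $A$ is a contraction such that $\Gamma(A)$ preserves the $L^2$-norm on $\cA$, then $A$ is an isometry. Indeed, $\Gamma(A^*A)$ fixes $\cA$ pointwise, and so does $\Gamma(P)$ for the projection $P=\lim_k(A^*A)^k$. Fullness gives $P=1$.

Let $K(\cA)$ be the set of contractive intertwiners $A:V\to V$ such that $\Gamma(A)$ fixes $\cA$ pointwise. This set is weakly compact and stable under products and adjoints. By the previous paragraph it consists of orthogonal operators. It is therefore a compact subgroup of $O(V)$ in the strong topology.

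Let $\cA'\subset L^\infty(\Omega_{V'})$ be another full invariant subalgebra, and let $\theta:\cA\to\cA'$ be an equivariant isomorphism. The relatively independent joining over $\theta$ has the Markov operator $\theta\circ\mathbb E_\cA$. Decompose it into ergodic components for a countable dense subgroup of $G$. Almost every component is a joining of $\Omega_V$ and $\Omega_{V'}$ in which $f$ and $\theta(f)$ coincide for all $f\in\cA$. Its Markov operator intertwines the dense subgroup, hence all of $G$. By Lemma \ref{linear}c),
\begin{equation}\label{integral}
\theta\circ\mathbb E_\cA=\int\Gamma(A_y)\,dy,\qquad\Gamma(A_y)|_\cA=\theta,\qquad\Gamma(A_y^*)|_{\cA'}=\theta^{-1}.
\end{equation}
By fullness, the intertwiners $A_y$ are orthogonal, and they conjugate $K(\cA)$ to $K(\cA')$.

For $\theta={\rm id}$ we have $A_y\in K(\cA)$, and (\ref{integral}) shows that every $K(\cA)$-invariant function lies in $\cA$. Thus
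\begin{equation}\label{galois}
\cA=L^\infty(\Omega_V)^{K(\cA)}.
\end{equation}

It remains to take an admissible pair $(V,K)$, put $\cA=L^\infty(\Omega_V)^K$, and check that $\cA$ is full and $K(\cA)=K$. Ergodicity is Lemma \ref{linear}a). If $v_1,\dots,v_n$ is an orthonormal basis of a finite dimensional $K$-invariant subspace, then $\sum v_i^2$ is $\cA$-measurable. These subspaces span $V$, so $\cA$ is full.

The compact group $\tilde K=K(\cA)$ contains $K$, and by (\ref{galois}) the two groups have the same fixed vectors in $L^2(\Omega_V)$. By Lemma \ref{degree}b), $V\otimes V$ has no $G$-fixed vectors, so $V_\C$ has no nonzero finite dimensional $G$-invariant subspaces. Hence each irreducible representation of $\tilde K$ that occurs in $V_\C$ has infinite multiplicity. It follows that $L^2(\Omega_V)$ contains all tensor products of these representations. Since $V_\C$ is faithful and self-conjugate, $L^2(\Omega_V)$ contains every irreducible representation of $\tilde K$. If $K\ne\tilde K$, then a nontrivial irreducible subrepresentation of $L^2(\tilde K/K)$ has a $K$-fixed vector, which is a contradiction. This proves Theorem \ref{main}. \qed

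\medskip
The Koopman operators of measure preserving transformations form a closed subgroup of the unitary group of $L^2(\Omega)$. So an action as in Corollary \ref{countable} extends to $U(M)$, and the corollary follows.

\section{The actions of $\Aut R$ and the orthogonal group}

\subsection{Decomposing a representation of $\Aut R$}

\begin{Lm}\label{schur}
Every unitary representation of $\Aut R$ is a direct sum of copies of the $S_\lambda(L_0)$. These are irreducible and pairwise inequivalent.
\end{Lm}

\begin{proof}
Regard the representations as representations of $U(R)$. By density this changes neither invariant subspaces nor intertwiners. The space $L_0=L^2(R)^0$ has degree $2$, so $S_\lambda(L_0)$ has degree $2|\lambda|$. Together with \cite[Theorem 2]{NS}, this gives the second assertion.

For the first, Proposition \ref{reps} allows us to assume that the representation space $\cH$ lies in a multimodule $\cK$. Let $F_m$ be increasing matrix subfactors that generate $R$, and put $N_m=F_m'\cap R$. Every neighborhood of the identity in $\Aut R$ contains $\Ad U(N_m)$ for large $m$. Hence the vectors fixed by some $U(N_m)$ are dense in $\cH$.

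Let $\xi$ be fixed by $U(N_m)$. Apply Lemma \ref{matchings} over $N_m$ to the functional $\langle\cdot,\xi\rangle$, with $\cK_2=\cK_3=\C$. We get $\xi\in\sum_\sigma\cE_\sigma$, where $\cE_\sigma\subset\cK$ is the space of vectors that are $N_m$-central at all $p$ links of the matching $\sigma$. For $\eta,\eta'\in\cE_\sigma$ and $x_i\in N_m$ we have
$$
\Big\langle\prod_i\ell_i(x_i)\eta,\eta'\Big\rangle=\prod_i{\rm tr}(x_i)\,\langle\eta,\eta'\rangle,
$$
because the left hand side is normal and tracial in each $x_i$. So $\cE_\sigma$ generates the $N_m$-multimodule $L^2(N_m)^{\otimes p}\otimes\cE_\sigma$. Moreover, $\cE_\sigma$ is a module over the matrix algebra $(F_m\otimes F_m^{\rm op})^{\otimes p}$, hence a multiple of $L^2(F_m)^{\otimes p}$. Thus the $R$-multimodule generated by $\cE_\sigma$ is a multiple of $L^2(R)^{\otimes p}=(\C\oplus L_0)^{\otimes p}$. Therefore $\cH$ lies in the closed span of copies of the irreducible representations $S_\lambda(L_0)$, and is a direct sum of such copies.
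\end{proof}

Since $S_\lambda(L_0)$ is the complexification of $S_\lambda(H)$, every orthogonal representation of $\Aut R$ has the form $\bigoplus_\lambda S_\lambda(H)\otimes E_\lambda$. Its orthogonal commutant is $\prod_\lambda O(E_\lambda)$.

\subsection{The proof of Theorem \ref{autR}}

An ergodic action of $\Aut R$ gives an ergodic action of $U(R)$. By Theorem \ref{main} the latter is $\Omega_V/K$. Let $\rho$ be the representation of $U(R)$ in $V$, and let $\cA=L^\infty(\Omega_V)^K$. We claim that $\rho$ comes from a representation of $\Aut R$.

Fix a free ultrafilter $\omega$. A unitary of $R'\cap R^\omega$ is represented by unitaries $u_n$ with $\Ad u_n\to{\rm id}$ along $\omega$. Let $A$ be the weak limit of $\rho(u_n)$ along $\omega$. By continuity of $\rho$, it does not depend on the representatives. The operator $\Gamma(A)$ fixes $\cA$ pointwise. Also, $A$ commutes with every $\rho(v)$, because $u_nvu_n^*\to v$. Thus $A\in K(\cA)=K$, and the convergence is strong.

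We obtain a homomorphism $U(R'\cap R^\omega)\to K$. Its values are limits of operators $\rho(u_n)$ and commute with all such operators, so its range is commutative. But $R'\cap R^\omega$ is a ${\rm II}_1$-factor \cite[Ch.~XIV]{Ta}, and the unitary group of a ${\rm II}_1$-factor equals its commutator subgroup \cite{Br}. So the homomorphism is trivial.

As $\omega$ was arbitrary, $\Ad u_n\to{\rm id}$ implies $\rho(u_n)\to1$. Hence $\rho$ is a continuous representation of $\Inn R$ and extends to $\Aut R$. The classification of the ergodic actions now follows from Theorem \ref{main} and Lemma \ref{schur}.

Consider finally an arbitrary action of $\Aut R$. By Theorem \ref{invariant} we may assume that it preserves $\mu$. Write $L^2(\Omega)=\bigoplus_\lambda S_\lambda(L_0)\otimes\cE_\lambda$ and extend the Koopman representation to $O(H)$ by $\tilde\pi(o)=\bigoplus_\lambda S_\lambda(o)\otimes1$. This extension is compatible with all intertwiners of $\Aut R$, and it fixes the constants. It is enough to show that each $\tilde\pi(o)$ preserves positivity, since it is then induced by a measure preserving transformation.

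For $\Omega_V/K$ this is clear. The group $O(H)$ acts on $V$ and commutes with $K$. Its Koopman representation is contained in a sum of tensor powers of $L_0$, so it coincides with $\tilde\pi$.

In general, take the ergodic decomposition $\mu=\int\mu_y\,dy$ for a countable dense subgroup $\Lambda\subset\Aut R$. The algebra of invariant functions commutes with $\Aut R$, so it acts on the spaces $\cE_\lambda$ and disintegrates them as $\int^\oplus\cE_{\lambda,y}\,dy$. For almost every $y$, the representation of $\Lambda$ in $L^2(\mu_y)$ is then $\bigoplus_\lambda S_\lambda(L_0)\otimes\cE_{\lambda,y}$. In particular, it extends continuously to $\Aut R$, and $\mu_y$ gives an ergodic action of $\Aut R$. So $\tilde\pi(o)=\int^\oplus\tilde\pi_y(o)\,dy$ preserves positivity. \qed

\section{The cocycles of Gaussian actions}

\begin{Lm}\label{spatial}
Let $G=U(M)$ act ergodically on $\Omega$ and continuously on a Polish space $Y$. If a measurable map $\phi:\Omega\to Y$ satisfies $\alpha_g(\phi)=g^{-1}\phi$ for all $g\in G$, then $\phi$ is constant.
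\end{Lm}

\begin{proof}
Let $(F_m)$ be adapted to $L^2(\Omega)$, and let $G_0$ be the closure of $\bigcup_mSU(F_m)$. The Haar measures of the groups $SU(n)$ concentrate in the Hilbert--Schmidt metric \cite{GM}, and this metric dominates the operator norm. So $G_0$ is a L\'evy group. By \cite[Theorem 1.1]{GTW}, an invariant probability measure for a Borel action of a L\'evy group is carried by the fixed points. Applied to the law of $\phi$, this shows that $\phi$ is $G_0$-invariant. By Lemma \ref{degree}c), the group $G_0$ acts ergodically on $\Omega$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{cocycles}]
First let $G=U(M)$. Suppose that $L\subset U(E)$, and let $\cT=L^2(\Omega_V;E)$ be the equivariant bundle defined by $c$. Each ergodic extension $\Omega_\iota$ from Lemma \ref{bundles} has a Gaussian extension. By Lemma \ref{linear}b), the latter is $\Omega_{V\oplus V_\iota}=\Omega_V\times\Omega_{V_\iota}$. Hence $\cT$ is a subbundle of a bundle $L^2(\Omega_V;E')$ whose cocycle is a representation $\rho'$ of $G$ in $E'=\bigoplus L^2(\Omega_{V_\iota})$, with finite repetitions of the summands.

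The projection onto $\cT$ is a measurable field $P$ of projections in $E'$, and $\alpha_g(P)=\rho'(g)^{-1}P\rho'(g)$. By Lemma \ref{spatial} it is constant. Therefore $c(g)\alpha_g(w)=w\rho(g)$ for some $w\in L^0(\Omega_V,U(E))$ and some representation $\rho$ of $G$ in $E$.

Let $G$ act on the Polish space $L\backslash U(E)$ by $g\cdot Lv=Lv\rho(g)^{-1}$. The map $\phi=Lw$ satisfies the hypothesis of Lemma \ref{spatial}. Thus $w=w_1w_0$ with $w_1\in L^0(\Omega_V,L)$ and $w_0\in U(E)$. Then
$$
w_1^{-1}c(g)\alpha_g(w_1)=w_0\rho(g)w_0^{-1}
$$
is constant on $\Omega_V$ and lies in $L$.

For $\Aut R$, apply this to the cocycle $c\circ\Ad$ of $U(R)$. The function $w_1^{-1}c(g)\alpha_g(w_1)$ is constant for $g\in\Inn R$, hence for all $g$ by continuity.
\end{proof}

\section{The tensor form of a unitary representation}\label{tensor}

Here we prove Proposition \ref{reps}. Its model is the theorem of Kirillov and Olshanski \cite{Ki,Ol} on the unitary group of a Hilbert space. Tensor representations of unitary groups of operator algebras were studied in \cite{BN,N2}.

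Let $\pi$ be a unitary representation of $G=U(M)$ in $\cH$. Fix a faithful normal state $\varphi$, equal to the trace if $M$ is finite, and put $\|x\|_\varphi=\varphi(x^*x)^{1/2}$. The sets $\{u:\|u-1\|_\varphi<t\}$ form a neighborhood base at $1\in G$.

\subsection{The reduction to norm continuous representations}

The next lemma uses a minimax argument of Maurey--Nikishin type \cite{Ma}.

\begin{Lm}\label{lipschitz}
The vectors $\eta$ for which there is $L$ with
\begin{equation}\label{lip}
\|\pi(u)\eta-\eta\|\le L\|u-1\|_\varphi\qquad\text{for all }u\in G
\end{equation}
are dense in $\cH$.
\end{Lm}

\begin{proof}
Fix a unit vector $\xi$ and a closed ball $\mathcal B$ around it. By continuity and Chebyshev's inequality, there is $\delta>0$ such that $\int\pi(u)\xi\,d\nu(u)\in\mathcal B$ for every probability measure $\nu$ with $\int\|u-1\|_\varphi^2\,d\nu\le2\delta$.

The functions $q_u(\eta)=\|\pi(u)\eta-\eta\|^2/\|u-1\|_\varphi^2$, $u\ne1$, are convex and weakly lower semicontinuous. Consider a finite convex combination $q=\sum t_jq_{u_j}$. With $c_j=t_j/\|u_j-1\|_\varphi^2$, put
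$$
A=\sum_jc_j\big(2-\pi(u_j)-\pi(u_j)^*\big),\qquad a=\sum_jc_j(2-u_j-u_j^*).
$$
Then $q(\eta)=\langle A\eta,\eta\rangle$ and $\varphi(a)=1$. Let $\nu$ be the law at time $\delta$ of the random walk on $G$ that jumps by $u_j$ and by $u_j^*$, each at rate $c_j$. Then $\int\pi(u)\,d\nu=e^{-\delta A}$ and
$$
\int\|u-1\|_\varphi^2\,d\nu=2\varphi(1-e^{-\delta a})\le2\delta.
$$
So $\eta=e^{-\delta A}\xi$ lies in $\mathcal B$, and $q(\eta)\le1/\delta$. The ball $\mathcal B$ is weakly compact and convex. By the minimax theorem, one vector $\eta\in\mathcal B$ satisfies $q_u(\eta)\le1/\delta$ for all $u$.
\end{proof}

Let $\cD$ be the invariant subspace of those $\xi$ for which $\|\pi(u)\xi-\xi\|=O(\|u-1\|)$. Such a vector lies in the domain of every $d\pi(x)$, $x=x^*$, and $\|d\pi(x)\xi\|=O(\|x\|)$. The map $x\mapsto d\pi(x)\xi$ is additive, because $e^{it(x+y)}-e^{itx}e^{ity}=O(t^2)$ in norm. Extend it complex linearly. For self-adjoint $x,y$ and $\xi_t=\pi(e^{-itx})\xi$ we have $\langle d\pi(y)\xi_t,\xi_t\rangle=\langle d\pi(e^{itx}ye^{-itx})\xi,\xi\rangle$, and $d\pi(y)\xi_t$ is continuous in $t$. Differentiating at $t=0$ and using bilinearity, we get
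\begin{equation}\label{commutator}
\langle d\pi(v^*v-vv^*)\xi,\xi\rangle=\|d\pi(v)\xi\|^2-\|d\pi(v^*)\xi\|^2\qquad(v\in M,\ \xi\in\cD).
\end{equation}

\begin{Lm}\label{normcont}
The representation $\pi$ is a direct sum of norm continuous representations.
\end{Lm}

\begin{proof}
Choose projections $e_m\downarrow0$ such that $p_m=1-e_m$ is a sum of $n_m$ projections equivalent to $e_m$, with $n_m\varphi(e_m)\le1$. For finite $M$ take $\varphi(e_m)=2^{-m}$. For infinite $M$ take $e_m\sim p_m$. For a projection $q$ put $G_q=\{u\in G:u-1\in qMq\}$.

Fix $e=e_m$ and $p=p_m$. Let $P_m$ be the projection onto the $G_e$-fixed vectors. It commutes with $\pi(G_p)$. It also preserves $\cD$, since $P_m\xi$ lies in the closed convex hull of $\pi(G_e)\xi$. For $\xi\in P_m\cD$ and $v,v'\in eMp$ put
$$
B(v,v')=\langle d\pi(v)\xi,d\pi(v')\xi\rangle+\langle d\pi(v'^*)\xi,d\pi(v^*)\xi\rangle .
$$
Then $B(wv,wv')=B(v,v')$ for $w\in G_e$. Hence $B(av,v')=B(v,a^*v')$ for $a\in eMe$. If $(v_i)$ and $(w_k)$ are finite families in $eMp$ with $\sum v_i^*v_i=\sum w_k^*w_k=p$, then
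$$
\sum_kB(w_k,w_k)=\sum_{i,k}B(w_kv_i^*v_i,w_k)=\sum_{i,k}B(v_i,v_iw_k^*w_k)=\sum_iB(v_i,v_i).
$$
Denote the common value by $\mathfrak q(\xi)$. Replacing $v_i$ by $v_ig$ shows that the quadratic form $\mathfrak q$ is $G_p$-invariant. It is closable, because
\begin{equation}\label{parallelogram}
2B(v,v)=\|d\pi(v+v^*)\xi\|^2+\|d\pi(iv-iv^*)\xi\|^2 .
\end{equation}
Its closure defines a positive self-adjoint operator $A_m$ in $P_m\cH$ that commutes with $\pi(G_p)$.

Let $x\in pMp$ be self-adjoint with $\|x\|\le1$. Compute $\mathfrak q$ with the family consisting of $v_ix_+^{1/2}$, $v_ix_-^{1/2}$ and $v_i(p-|x|)^{1/2}$. Since $d\pi(eMe)\xi=0$, formula (\ref{commutator}) gives $|\langle d\pi(x)\xi,\xi\rangle|\le\mathfrak q(\xi)$. Polarization and integration in $t$ yield
$$
|\langle(\pi(e^{itx})-1)\xi,\xi'\rangle|\le|t|\,\mathfrak q(\xi)^{1/2}\mathfrak q(\xi')^{1/2},
$$
and this extends to the closure of $\mathfrak q$. Therefore, on the spectral subspace $\{A_m\le D\}$,
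\begin{equation}\label{bound}
\|d\pi(x)\|\le D\|x\|\qquad\text{for all }x=x^*\in p_mMp_m.
\end{equation}

Let $Q_{m,D}$ be the projection onto the largest closed $G_{p_m}$-invariant subspace where (\ref{bound}) holds. This subspace is the intersection of the corresponding spectral subspaces of the operators $d\pi(x)$. The projections $Q_{m,D}$ decrease in $m$ to a projection $Q_D$. Since $e^{itp_mxp_m}\to e^{itx}$ strongly, $Q_D\cH$ is $G$-invariant, and (\ref{bound}) holds on it for all $x=x^*\in M$.

It remains to show that $Q_D\to1$ as $D\to\infty$. Let $\eta$ satisfy (\ref{lip}), and take for $(v_i)$ a family of $n_m$ partial isometries. For $x=v_i+v_i^*$ or $x=iv_i-iv_i^*$, and for $w\in G_e$, we have $w^*x^2w\le v_i^*v_i+e$. By (\ref{lip}) and convexity,
$$
\|d\pi(x)P_m\eta\|^2\le L^2\varphi(v_i^*v_i+e).
$$
Now (\ref{parallelogram}) gives $\mathfrak q(P_m\eta)\le2L^2$, so $\|(1-Q_{m,D})P_m\eta\|^2\le2L^2/D$. The groups $G_{e_m}$ shrink to $1$, so $P_m\eta\to\eta$. Thus $\|(1-Q_D)\eta\|^2\le2L^2/D$, and Lemma \ref{lipschitz} finishes the proof.
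\end{proof}

\subsection{The vectors of extreme weight}

\begin{proof}[\bf Proof of Proposition \ref{reps}]
By Lemma \ref{normcont} and Zorn's lemma, we may assume that $\cH\ne0$ and $\|d\pi(x)\|\le D\|x\|$ for $x=x^*$, and we need only find one nonzero subrepresentation contained in some $\cK^0$. The map $d\pi$ is normal. Indeed, on bounded sets of self-adjoint elements, $it\,d\pi(x)=\log\pi(e^{itx})$ for a fixed small $t$.

Write $M=M_n(\C)\otimes N$ with $n\ge2D+2$. Put $E_{kl}(y)=d\pi(e_{kl}\otimes y)$ and $E_{kl}=E_{kl}(1)$, so that
\begin{equation}\label{relations}
[E_{kl}(x),E_{k'l'}(y)]=\delta_{lk'}E_{kl'}(xy)-\delta_{kl'}E_{k'l}(yx).
\end{equation}
Every weight $\mathbf m\in\mathbb Z^n$ of the diagonal torus satisfies $|\mathbf m|=\sum|m_k|\le D$. Call a weight {\it extreme} if $|\mathbf m|$ is maximal. The operator $E_{kl}(y)$ adds $\epsilon_k-\epsilon_l$ to the weight. We claim that
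\begin{equation}\label{vanishing}
E_{kl}(y)=0\ \text{ on the space of an extreme weight $\mathbf m$ if }\ m_k\ge0\ge m_l.
\end{equation}
For $k\ne l$ this follows from maximality. For $k=l$, choose another zero coordinate $k'$. By (\ref{relations}), $E_{kk}(xy)=E_{k'k'}(yx)$ on the weight space. So $y\mapsto E_{kk}(y)$ is normal and tracial there, and it vanishes at $1$. Since $N$ is a factor, it vanishes identically.

Suppose that an extreme weight has $m_i\ge2$ and $m_k=0$. On its weight space $\|E_{ki}\xi\|^2=m_i\|\xi\|^2$, so $\mathbf m-\epsilon_i+\epsilon_k$ is also an extreme weight. Negative entries are treated in the same way. Hence there is an extreme weight equal to $1$ on a set $I_+$, to $-1$ on a set $I_-$, and to $0$ on the remaining set $I_0$. On its weight space $\cE$ put
$$
\ell_i(y)=E_{ii}(y)\quad(i\in I_+),\qquad r_j(y)=-E_{jj}(y)\quad(j\in I_-).
$$
For $k\in I_0$, relations (\ref{relations}) and (\ref{vanishing}) give, on $\cE$,
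$$
E_{ki}(x)^*E_{ki}(y)=\ell_i(x^*y),\qquad E_{jk}(x)^*E_{jk}(y)=r_j(yx^*).
$$
So $E_{ki}$ and $E_{jk}$ map $\cE$ isometrically into other weight spaces. The same computation applies to their adjoints, so they are onto. Consequently
\begin{equation}\label{legs}
E_{ki}(y)=E_{ki}\ell_i(y),\qquad E_{jk}(y)=E_{jk}r_j(y)\qquad\text{on }\cE,
\end{equation}
and $\ell_i(x^*y)=\ell_i(x)^*\ell_i(y)$, $r_j(yx^*)=r_j(x)^*r_j(y)$. Thus $\cE$ is an $N$-multimodule. Taking column spaces for $I_+$ and row spaces for $I_-$, we obtain the $M$-multimodule
$$
\cK=(\C^n)^{\otimes I_+}\otimes(\C^n)^{\otimes I_-}\otimes\cE .
$$

Choose disjoint sets $J_\pm\subset I_0$ with $|J_\pm|=|I_\pm|$, and let $J_0$ be the complement of $J_+\cup J_-$ in $\{1,\dots,n\}$. The ordered partition $(J_+,J_0,J_-)$ gives a block triangular decomposition $M=\mathfrak n^*\oplus\mathfrak l\oplus\mathfrak n$, with $\mathfrak l$ block diagonal and $\mathfrak n$ strictly block upper triangular. On the subspace
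$$
\cL=(\C^{J_+})^{\otimes I_+}\otimes(\C^{J_-})^{\otimes I_-}\otimes\cE\subset\cK
$$
define a bounded map $\Phi:\cL\to\cH$ by
$$
\Phi\Big(\bigotimes_i\delta_{k_i}\otimes\bigotimes_j\delta_{l_j}\otimes\xi\Big)=\prod_{i\in I_+}E_{k_ii}\prod_{j\in I_-}E_{jl_j}\,\xi .
$$
It is nonzero, because for distinct indices the product is an isometry on $\cE$.

The algebra $\mathfrak n$ and the $J_0$-block of $\mathfrak l$ annihilate $\cL$. By (\ref{vanishing}), they also annihilate $\Phi\cL$. Next, $\Phi$ intertwines the $J_+$- and $J_-$-blocks. To see this, note that these blocks annihilate $\cE$, and that for $k,k'\in J_+$ and $l,l'\in J_-$,
$$
[E_{kk'}(y),E_{k_ii}]=\delta_{k'k_i}E_{ki}(y),\qquad[E_{ll'}(y),E_{jl_j}]=-\delta_{ll_j}E_{jl'}(y).
$$
The operators on the right commute with all factors of the product defining $\Phi$. So they can be moved next to $\xi$, where (\ref{legs}) applies.

Thus $\Phi$ intertwines the self-adjoint Lie algebra $\mathfrak l$. Its polar part $\Phi_0$ is an isometric $\mathfrak l$-intertwiner on $\cL_0=\cL\ominus\ker\Phi\ne0$. By the Poincar\'e--Birkhoff--Witt theorem, every element $z$ of the enveloping algebra $\mathcal U$ of $M$ is congruent to an element of the enveloping algebra of $\mathfrak l$ modulo $\mathfrak n^*\mathcal U+\mathcal U\mathfrak n$. Hence
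$$
\langle z\Phi_0\xi,\Phi_0\xi'\rangle=\langle z\xi,\xi'\rangle\qquad(z\in\mathcal U,\ \xi,\xi'\in\cL_0).
$$
So $\cL_0$ and $\Phi_0\cL_0$ generate unitarily equivalent representations of $G$.

Finally, let $q=\sum_{k\in J_+}e_{kk}$. On $\cL$ we have $\ell_i(q)=1$ and $r_j(q)=0$, so $\cL$ is orthogonal to all central vectors. The representation generated by $\cL_0$ therefore lies in $\cK^0$.
\end{proof}

\end{document}
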